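\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}

\begin{document}

\title[Nuclear dimension of principal ample groupoids]{The nuclear dimension of uniform Roe algebras and of principal ample groupoids}
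\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $C^*$-algebra of an amenable principal ample groupoid has nuclear dimension at most one. The groupoid need not be minimal, second countable, or of finite dynamic asymptotic dimension. It follows that the nuclear dimension of the uniform Roe algebra of a metric space of bounded geometry is zero if the space has asymptotic dimension zero, infinite if the space fails property A, and one in every other case. This gives a negative answer to the question of Winter and Zacharias whether it equals the asymptotic dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{section introduction}

Nuclear dimension was introduced by Winter and Zacharias (\cite{winzac}) as a version of covering dimension for $C^*$-algebras. Among separable algebras its value zero characterizes the AF algebras, and its finiteness is the regularity hypothesis in the classification of simple nuclear $C^*$-algebras. One of the first estimates for it came from coarse geometry. If $Y$ is a metric space of bounded geometry, then the nuclear dimension of the uniform Roe algebra $C_u^*(Y)$ is at most the asymptotic dimension of $Y$ (\cite[Theorem 8.5]{winzac}). Winter and Zacharias asked whether the two numbers are always equal (\cite[Question 9.5]{winzac}). Guentner, Willett and Yu extended the estimate to principal \'etale groupoids, using dynamic asymptotic dimension (\cite{gwy}).

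There is some evidence for equality. Li and Willett proved that $C_u^*(Y)$ is locally finite dimensional only if $\asdim Y = 0$ (\cite{liwil}), so equality holds when $\asdim Y \le 1$. Li, Liao and Winter proved that $\asdim Y$ is recovered exactly if the approximations are required to respect the diagonal $\ell^\infty(Y)$ (\cite{llw}). On the other hand, nuclear dimension is known to collapse in several settings. If it is finite, it is at most one for simple separable unital algebras (\cite{cetww}). It is at most two for $C(T) \otimes \mathcal{Z}$ (\cite{tikwin}), and it is one for separable nuclear $\mathcal{O}_\infty$-stable algebras (\cite{bgsw}) and for the Toeplitz algebra (\cite{brawin}). Recent work of Glasner and Liu (\cite{glaliu}) and of Elek and Tim\'ar (\cite{eletim}) yields the bound one for all \emph{minimal} second countable amenable principal groupoids on the Cantor set. None of this applies to a uniform Roe algebra, which is far from simple and contains the compact operators as an ideal. As far as we know the question has remained open, even for $Y = \IZ^2$.

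A motivating example is a construction of Mitscher and Spielberg (\cite{mitspi}). They exhibit groupoids that are not AF but have AF $C^*$-algebras. Their groupoids are increasing unions of subgroupoids, each of which is AF away from a closed set of measure zero. Estimating along this decomposition gives nuclear dimension at most three, while a classification theorem shows that the true value is zero. Thus an obstruction carried by a small part of the unit space can disappear in the $C^*$-algebra, once the finite dimensional subalgebras are allowed to move away from the diagonal.

In this paper we prove a similar drop in dimension for an arbitrary amenable principal ample groupoid. We cut the groupoid along a small set of \emph{walls}, leaving an elementary subgroupoid, and then show that the $C^*$-algebra absorbs the walls. The result is that the nuclear dimension is at most one (Theorem \ref{main theorem}). This determines the nuclear dimension of every uniform Roe algebra (Corollary \ref{cor Roe}). For example, it equals one for $\IZ^d$ for all $d \ge 1$, and also for every space with property A and infinite asymptotic dimension. The same bound holds for all free actions of amenable groups on totally disconnected spaces, and for all separable nuclear $C^*$-algebras having a diagonal with totally disconnected spectrum.

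Two difficulties arise that are not present in \cite{mitspi}. Without minimality it is not enough for the walls to have small measure: they must be small compared with every local pattern that occurs in them, however rare. Also, no classification theorem is available, so we construct the required unitary equivalence by hand. Here we borrow two known devices. The splitting $1 = a + (1-a)$, where $a$ has large spectrum, comes from the work on simple algebras in \cite{sww, bbstww}. The cyclic shift along a slowly varying path comes from Voiculescu's proof of the homotopy invariance of quasidiagonality (\cite{voic}).

The paper is arranged as follows. Section \ref{section background} fixes notation and restates amenability in terms of tilings. Section \ref{section cancellation} proves a cancellation property of clopen sets, following an idea of Glasner and Liu. In section \ref{section walls} we construct tilings with small walls, and in section \ref{section absorbing} we absorb the walls. Section \ref{section main} contains the main theorem and its consequences. In section \ref{section twists} we extend it to twisted groupoids.

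\section{Background on principal ample groupoids}
\label{section background}

Throughout, $G$ is a locally compact Hausdorff \'etale groupoid that is principal and has totally disconnected unit space $X$. We do not assume second countability. Until section \ref{section main} we assume that $X$ is compact. We write $(y,x)$ for the arrow from $x$ to $y$. Thus $G$ is an equivalence relation on $X$, but it keeps its own topology.

The sum of the regular representations over the orbits represents $C_r^*(G)$ faithfully on $\ell^2(X)$, by $f\delta_x = \sum_y f(y,x)\delta_y$. A compact open bisection $S$ defines a partial bijection $s$ of $X$. Its characteristic function $T_S$ sends $\delta_x$ to $\delta_{sx}$, or to $0$ if $sx$ is undefined. These elements span a dense subspace of $C_r^*(G)$.

\begin{Definition}
A $C^*$-algebra $A$ has \textit{nuclear dimension at most $n$} if the identity of $A$ is a point-norm limit of compositions $\phi \circ \psi$, where $\psi : A \to D_0 \oplus \cdots \oplus D_n$ is completely positive and contractive, the $D_i$ are finite dimensional, and $\phi$ is a linear map whose restriction to each $D_i$ is a completely positive contraction of order zero.
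\end{Definition}

The order zero maps in this paper will be $*$-homomorphisms.

\begin{Definition}
A map $t$ from a clopen subset of $X$ to $X$ is \textit{admissible} if $\{(t(x),x)\}$ is a compact open subset of $G$. A \textit{graph} is a symmetric compact open set $\Gamma \subseteq G \setminus X$. A \textit{tiling} is a compact open subgroupoid $F$ containing $X$, and its equivalence classes are called \textit{tiles}.

When a graph is fixed, $d$ denotes its path metric (with the value $\infty$ allowed), and $B_r(\cdot)$ denotes the closed $r$-neighborhood of a point or a set. The \textit{$r$-wall} of a tiling $F$ is the clopen set
\[
W_r(F) = \{x \in X : B_r(x) \text{ is not contained in a single tile}\}.
\]
The \textit{$D$-components} of a set $Z \subseteq X$ are the classes of the equivalence relation on $Z$ generated by the pairs at distance at most $D$.
\end{Definition}

Balls of a given radius have uniformly bounded cardinality, as do the tiles of a tiling. The fibers of an admissible map defined on $X$ form a tiling. More generally, the inverse image of a tiling under such a map is a tiling.

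\begin{Lemma} \label{lem coloring}
Let $K \subseteq G$ be compact. There is a locally constant function $\kappa : X \to \{1,\ldots,p\}$, for some $p$, such that $\kappa(x) \ne \kappa(y)$ whenever $(x,y) \in K$ and $x \ne y$.
\end{Lemma}

\begin{proof}
The image of $K \setminus X$ in $X \times X$ is compact and misses the diagonal. Hence it misses $U \times U$ for every member $U$ of some finite clopen partition of $X$.
\end{proof}

\begin{Remark} \label{rem local rules}
Fix a graph, and let $\kappa$ be as in Lemma \ref{lem coloring} and injective on every ball of radius $R$. The map sending $x$ to the point of $B_R(x)$ with a given value of $\kappa$ (where there is one) is admissible. So anything determined by the rooted graph $B_R(x)$, together with finitely many locally constant functions on it, is a locally constant function of $x$. We call such a prescription a \textit{local rule}. Choices among finitely many options are always made by means of $\kappa$. We use three instances.

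\begin{enumerate}[(i)]
\item \textit{Roots.} The root of a tile is its point with least value of $\kappa$, where $\kappa$ is injective on tiles. The map sending a point to the root of its tile is admissible.

\item \textit{Maximal families.} Suppose that local rules specify a family of finite sets of bounded diameter, and a symmetric relation of conflict that holds only between sets at bounded distance. Then a maximal conflict-free subfamily can be chosen by a local rule. Indeed, choose $\kappa$ for so large a radius that distinct sets with the same image under $\kappa$ never conflict. Run through the finitely many images, adding at each step all sets that conflict with none already chosen.

\item \textit{Patterns.} Let $e$ be a locally constant function on $X$ that has $\kappa$ as one of its coordinates. The \textit{$R$-pattern} of $z$ is the isomorphism class of the rooted graph $B_R(z)$, with vertices decorated by $e$. There are finitely many patterns. If $z$ and $z'$ have the same pattern, there is a unique isomorphism $\theta_{z',z} : B_R(z) \to B_R(z')$ preserving roots and decorations.
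\end{enumerate}
\end{Remark}

\begin{Lemma} \label{lem finite dimensional}
Finitely many locally constant functions supported in a tiling $F$ lie in a common finite dimensional $C^*$-subalgebra of $C_r^*(G)$.
\end{Lemma}

\begin{proof}
Enumerate each tile in increasing order of $\kappa$. Partition the set of roots into finitely many clopen sets, on each of which the size of the tile and the matrices of the given functions are constant. Each of these sets determines a system of matrix units, and the span of all of them contains the given functions.
\end{proof}

Recall that $G$ is \textit{amenable} if for every compact $K \subseteq G$ and $\varepsilon > 0$ there is a nonnegative $\mu \in C_c(G)$ such that
\[
\Bigl| \sum_z \mu(z,x) - 1 \Bigr| < \varepsilon \quad \text{and} \quad \sum_z |\mu(z,x) - \mu(z,y)| < \varepsilon \qquad \text{for } (x,y) \in K.
\]
This holds if and only if $C_r^*(G)$ is nuclear (\cite[Theorem 5.6.18]{brooza}). The next lemma is a known reformulation (compare \cite{eletim}). Its proof uses random orderings as in \cite{broder}.

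\begin{Lemma} \label{lem many tilings}
Let $G$ be amenable, and fix a graph, $r \ge 1$ and $\varepsilon > 0$. There are tilings $F_1, \ldots, F_J$ with connected tiles such that each point of $X$ lies in $W_r(F_j)$ for at most $\varepsilon J$ values of $j$.
\end{Lemma}

\begin{proof}
Let $b$ bound the cardinalities of the balls of radius $r$. Choose $\mu$ for $K = \{(x,y) : d(x,y) \le r\}$ and a small tolerance. After a small perturbation, $\mu$ is locally constant with values in $\frac1n \IN$ for some $n$. Put $S_x = \{(z,i) : 1 \le i \le n\mu(z,x)\}$. If the tolerance is small enough, these sets are nonempty and
\[
|S_x \triangle S_y| \le \tfrac{\varepsilon}{b} |S_x \cup S_y| \qquad \text{for } (x,y) \in K.
\]
Choose $\kappa$ so that $(z,i) \mapsto (\kappa(z),i)$ is injective on each of these unions. The pairs $(\kappa(z),i)$ range over a finite set. For each linear ordering of that set, let $\sigma(x)$ be the first coordinate of the least element of $S_x$. The fibers of $\sigma$ form a tiling.

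If the least element of $S_x \cup S_y$ lies in $S_x \cap S_y$, then $\sigma(x) = \sigma(y)$. Hence $\sigma(x) \ne \sigma(y)$ for a proportion at most $\varepsilon/b$ of the orderings, and $x$ lies in the $r$-wall for a proportion at most $\varepsilon$. Finally, replace each tile by its connected components. Since balls are connected, this does not change the $r$-wall.
\end{proof}

\begin{Example} \label{ex coarse}
Let $Y$ be a metric space of bounded geometry, meaning that balls of each radius have uniformly bounded cardinality. The uniform Roe algebra $C_u^*(Y)$ is the norm closure of the bounded operators of finite propagation on $\ell^2(Y)$. The coarse groupoid $G(Y)$ of \cite{sty} is Hausdorff, \'etale and principal, with unit space $\beta Y$, and $C_r^*(G(Y)) \cong C_u^*(Y)$ (see also \cite[Chapter 10]{roe}). This algebra is nuclear if and only if $Y$ has property A (\cite[Theorem 5.3]{sty}).
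\end{Example}

\section{Cancellation in the type semigroup}
\label{section cancellation}

For compact open sets $U, V \subseteq X \times \IN$ we write $[U] \le [V]$ if there is an injection $U \to V$ that is admissible for the product of $G$ with the full equivalence relation on $\IN$. Sums are defined by disjoint union. This gives the usual preordered \textit{type semigroup} of $G$, whose elements we denote by $\fa, \fb, \ldots$. In this section we prove the following.

\begin{Proposition} \label{prop cancellation}
Let $G$ be amenable and $n \ge 1$. If $9n\fa \le n\fb$, then $\fa \le \fb$.
\end{Proposition}

For coarse groupoids this is immediate from Hall's marriage theorem, so the reader interested only in uniform Roe algebras may skip the section. In general we use a three-to-two cancellation. That idea is due to Glasner and Liu (\cite{glaliu}) and was carried over to groupoids in \cite{eletim}. Our argument on trees is also close to \cite{ggkn}. We claim no novelty for the method, but we give a proof in the form that we need.

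\begin{Lemma} \label{lem three to two}
Let $G$ be amenable.
\begin{enumerate}[(i)]
\item If $3\fa \le 2\fb$, then $\fa \le \fb$.
\item If $2\fa \le 2\fb$ and $\ell \ge 1$, there is $\fe$ with $\fa \le \fb + \fe$ and $\ell \fe \le \fa$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The product of $G$ with a finite full equivalence relation is amenable. So we may assume that $\fa = [V]$ and $\fb = [E]$ for disjoint clopen sets $V, E \subseteq X$. Let $m = 3$ in case (i) and $m = 2$ in case (ii), and fix an admissible injection $V \times \{1,\ldots,m\} \to E \times \{1,2\}$. We regard it as a multigraph with vertex set $V$. The ends of an edge $e \in E$ are the elements mapped into $\{e\} \times \{1,2\}$, so every vertex carries $m$ ends. Edges with no end are discarded. An edge with only one end, or with both ends at one vertex, counts as a cycle of length one. Two parallel edges form a cycle of length two. Distances refer to this multigraph, and all choices are made by local rules.

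Let $R \ge 1$. Choose a maximal family of vertex-disjoint cycles of length at most $2R+1$, and let $V_0$ be the set of vertices within distance $R$ of them. Orient these cycles, and assign to each of their vertices the outgoing edge. To each other vertex of $V_0$ assign an edge leading closer to the chosen cycles. This assignment is injective, and it uses only edges having all ends in $V_0$.

If $v \notin V_0$, then the subgraph spanned by $B_R(v)$ is a tree. Otherwise it would contain a cycle of length at most $2R+1$, and by maximality that cycle would meet a chosen one.

(i) Take $F_1,\ldots,F_J$ from Lemma \ref{lem many tilings}, for the graph of adjacent vertices, with $r = 1$ and $\varepsilon = \frac14$. Let $R$ bound the cardinalities of all their tiles. For $v \in V \setminus V_0$ the $F_j$-tile of $v$ is a tree, so it contains a unique path from $v$ to its root. One of the three edges at $v$ begins this path for at most $J/3$ values of $j$. Assign such an edge to $v$.

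Suppose that distinct vertices $v, w \notin V_0$ receive the same edge $e$. Since $\frac13 + \frac13 + \frac14 < 1$, there is $j$ such that $v$ and $w$ lie in one $F_j$-tile, and neither of their paths to the root begins with $e$. This is impossible, because the tile is a tree containing $e$. Moreover an edge assigned to $v \notin V_0$ has an end outside $V_0$, so it was not used before. We obtain an admissible injection $V \to E$.

(ii) Take $R = \ell$. Let $T \subseteq V \setminus V_0$ be maximal with pairwise distances greater than $2\ell$. Each vertex outside $V_0 \cup T$ is within $2\ell$ of $T$. Assign to it an edge leading closer to $V_0 \cup T$. Together with the assignment on $V_0$, this gives an admissible injection $V \setminus T \to E$. The balls of radius $\ell$ about the points of $T$ are disjoint paths with $2\ell + 1$ vertices, so $\ell [T] \le [V]$. Put $\fe = [T]$.
\end{proof}

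\begin{proof} \textit{(of Proposition \ref{prop cancellation}.)}
Repeated use of Lemma \ref{lem three to two}(i) gives
\begin{equation} \label{eqn powers}
3^k \fa \le 2^k \fb \implies \fa \le \fb.
\end{equation}
We claim that if $2^k \fa \le 2^k \fb$ and $\ell \ge 1$, then there is $\fe$ with $\fa \le \fb + \fe$ and $\ell \fe \le \fb$. This is clear for $k = 0$. For $k \ge 1$, Lemma \ref{lem three to two}(ii) gives $\fe_1$ with
\[
2^{k-1} \fa \le 2^{k-1} \fb + \fe_1 \quad \text{and} \quad 3^{k+1} \ell \fe_1 \le 2^{k-1} \fa \le 2^k \fb.
\]
By \eqref{eqn powers}, $3\ell \fe_1 \le \fb$. Since $2^{k-1}\fa \le 2^{k-1}(\fb + \fe_1)$, the inductive hypothesis gives $\fe_2$ with $\fa \le \fb + \fe_1 + \fe_2$ and $9\ell \fe_2 \le \fb + \fe_1 \le 2\fb$. Then $3\ell \fe_2 \le \fb$. Hence $3\ell(\fe_1 + \fe_2) \le 2\fb$, and so $\ell(\fe_1 + \fe_2) \le \fb$. This proves the claim. Taking $\ell = 1$, we see that $2^k\fa \le 2^k \fb$ implies $\fa \le 2\fb$.

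Now let $9n\fa \le n\fb$, and choose $k$ with $2^k \le n < 2^{k+1}$. Then $2^k(9\fa) \le 2^k(2\fb)$, so $9\fa \le 4\fb$. By \eqref{eqn powers}, $\fa \le \fb$.
\end{proof}

\section{Tilings with small walls}
\label{section walls}

Throughout this section $G$ is amenable and a graph is fixed. A \textit{coloring} is a locally constant function $c$ from $X$ to a finite set, and we write $X_\gamma = c^{-1}(\gamma)$. We first show that a wall can be made small inside all colors at once.

\begin{Proposition} \label{prop small walls}
Let $c$ be a coloring and let $r, K \ge 1$ be integers. There is a tiling $F$ such that $K[W_r(F) \cap X_\gamma] \le [X_\gamma]$ for every color $\gamma$.
\end{Proposition}

For example, let $G = G(\IZ^2)$ and $K \ge 2$. If one color is a line, the wall must meet that line in a set of density at most $1/K$. If one color is a single point, the wall must avoid it. The proof needs some notation and two lemmas.

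\begin{Notation}
Put $\varepsilon = 1/(9K)$, and let $b$ bound the cardinalities of the balls of radius $r$. Choose $F_1, \ldots, F_J$ by Lemma \ref{lem many tilings} for $r$ and $\varepsilon/(2b)$. Let $\rho$ bound the diameters of their tiles, let $z_j(x)$ be the root of the $F_j$-tile of $x$, and put $R = r + \rho$. Choose an integer $m \ge 2b^2J^2/\varepsilon$, and let $\Lambda = \{1,\ldots,m\}^J$ be the set of \textit{labels}.

For $\lambda : X \to \Lambda$ put $\sigma_\lambda(x) = z_j(x)$, where $j$ is the least index minimizing the number $\lambda(z_j(x))_j$. If $\lambda$ is locally constant, the fibers of $\sigma_\lambda$ form a tiling $F_\lambda$ whose tiles have diameter at most $2\rho$. The restriction of $\sigma_\lambda$ to $B_r(x)$ depends only on the restriction of $\lambda$ to $B_R(x)$. We call a function $B_R(x) \to \Lambda$ \textit{bad for $x$} if the resulting map is not constant on $B_r(x)$.
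\end{Notation}

\begin{Lemma} \label{lem random labels}
For each $x$, the proportion of functions $B_R(x) \to \Lambda$ that are bad for $x$ is at most $\varepsilon$.
\end{Lemma}

\begin{proof}
Let $I = \{(z_j(y),j) : y \in B_r(x),\ 1 \le j \le J\}$, so that $J \le |I| \le bJ$. If $\lambda$ is chosen uniformly at random, the scores $\lambda(z)_j$, for $(z,j) \in I$, are independent and uniform in $\{1,\ldots,m\}$. The probability that two scores agree is at most $b^2J^2/m \le \varepsilon/2$. Given that no two agree, the position of the least score is uniform in $I$.

At most $b \cdot \varepsilon J/(2b) \le \varepsilon |I|/2$ of the pairs $(z,j) \in I$ have $x \in W_r(F_j)$. If the least score is attained only at some other pair $(z,j)$, then $z_j(y) = z$ for all $y \in B_r(x)$, and hence $\sigma_\lambda = z$ on $B_r(x)$.
\end{proof}

Next we choose labels that imitate random ones inside every color. This is possible away from a sparse set.

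\begin{Lemma} \label{lem equidistribution}
Let $D \ge 1$. There are a locally constant function $\lambda : X \to \Lambda$ and a clopen set $Z \subseteq X$ such that
\begin{enumerate}[(i)]
\item the $D$-components of $Z$ have uniformly bounded cardinality;
\item the set $W' = W_r(F_\lambda) \setminus B_R(Z)$ satisfies $K[W' \cap X_\gamma] \le [X_\gamma]$ for every $\gamma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $\kappa : X \to \{1,\ldots,p\}$ injective on balls of radius $2R$, and put
\[
e(y) = \bigl(\kappa(y), c(y), \kappa(z_1(y)), \ldots, \kappa(z_J(y))\bigr).
\]
We give each point a mark in $\Lambda \cup \{*\}$, treating the points of $\kappa^{-1}(t)$ at stage $t = 1, \ldots, p$. The \textit{state} of $z \in \kappa^{-1}(t)$ is its $2R$-pattern for the decoration consisting of $e$ and the marks given before stage $t$. The total number of possible states, over all stages, has a bound $n_1$ that does not depend on how the marks are chosen. Put $n_2 = n_1|\Lambda|$ and $L = Dn_2$.

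At stage $t$, choose a maximal disjoint family of subsets of $\kappa^{-1}(t)$, each of which has diameter at most $L$ and consists of exactly $|\Lambda|$ points with a common state. Call these sets \textit{groups}. Mark the points of each group bijectively by $\Lambda$, and mark the other points of $\kappa^{-1}(t)$ by $*$. In the end let $Z$ be the set of points marked $*$. Let $\lambda$ be given by the marks off $Z$, and be constant on $Z$.

(i) By maximality, a set of diameter at most $L$ contains fewer than $|\Lambda|$ points of $Z$ with a given state. So it contains fewer than $n_2$ points of $Z$. A $D$-component with at least $n_2$ points would contain $n_2$ points forming a set of diameter at most $Dn_2 = L$. Thus there is no such component.

(ii) Let $\tau$ be an $R$-pattern for the decoration $e$, and let $X_\tau$ be the set of points having this pattern. For $x \in X_\tau$ list the points of $B_R(x)$ in increasing order of $\kappa$. Their number $h$, and their values of $\kappa$, depend only on $\tau$. For a word $w \in \Lambda^l$ with $0 \le l \le h$, let $A_w$ be the set of $x \in X_\tau$ for which the first $l$ points of the list have marks $w$.

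Let $l < h$ and $\alpha, \beta \in \Lambda$. For $x \in A_{w\alpha}$ let $z$ be the $(l+1)$st point of the list, and let $z'$ be the point with mark $\beta$ in the group of $z$. The points $z$ and $z'$ have the same state, and $B_R(x) \subseteq B_{2R}(z)$. Hence $\theta_{z',z}(x)$ has pattern $\tau$, its first $l$ points have marks $w$, and its next point is $z'$. Thus $x \mapsto \theta_{z',z}(x)$ is an admissible map $A_{w\alpha} \to A_{w\beta}$. Exchanging $\alpha$ and $\beta$ gives its inverse. Since the sets $A_{w\beta}$, for $\beta \in \Lambda$, are disjoint subsets of $A_w$, we get $|\Lambda| [A_{w\alpha}] \le [A_w]$. Therefore, with $n = |\Lambda|^h$,
\[
n[A_w] \le [X_\tau] \qquad \text{for all } w \in \Lambda^h.
\]

The pattern $\tau$ determines the maps $z_j$ on $B_r(x)$. So whether a word $w \in \Lambda^h$ is bad for $x \in X_\tau$ depends only on $\tau$. The set $W' \cap X_\tau$ is the union of the $A_w$ over the bad words, and by Lemma \ref{lem random labels} there are at most $n/(9K)$ of these. It follows that $9nK[W' \cap X_\tau] \le n[X_\tau]$. By Proposition \ref{prop cancellation}, $K[W' \cap X_\tau] \le [X_\tau]$. Each $X_\gamma$ is a disjoint union of sets $X_\tau$, so we may sum.
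\end{proof}

\begin{proof} \textit{(of Proposition \ref{prop small walls}.)}
Apply Lemma \ref{lem equidistribution} with $D = 2(R + r + \rho)$. Let $F$ be the equivalence relation generated by $F_\lambda$ and the pairs $(x,z)$ with $z \in Z$ and $d(x,z) \le R + r$. If $z, z' \in Z$ are both within $R+r$ of one $F_\lambda$-tile, then $d(z,z') \le D$. So each class of $F$ either is an $F_\lambda$-tile, or lies within $R + r + 2\rho$ of a single $D$-component of $Z$. The classes therefore have bounded cardinality, and $F$ is a tiling.

Since $F \supseteq F_\lambda$ we have $W_r(F) \subseteq W_r(F_\lambda)$. If $x \in B_R(Z)$ then $B_r(x)$ lies in one tile of $F$. Hence $W_r(F) \subseteq W'$.
\end{proof}

We can now give each point of the wall many private copies, far from the wall and from one another.

\begin{Theorem} \label{thm partners}
Let $c$ be a coloring and let $r, K \ge 1$ be integers. There are a tiling $F$ and an admissible injection
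\[
\pi : W_r(F) \times \{1,\ldots,K\} \to X
\]
such that $c(\pi(z,k)) = c(z)$ for all $z$ and $k$, and such that the points of the range of $\pi$ are at distance greater than $r$ from each other and from $W_r(F)$.
\end{Theorem}

\begin{proof}
Let $q$ be the number of colors and put $L = 4rq$. Choose a clopen set $Q$ that is maximal subject to two conditions: distinct points are at distance greater than $r$, and distinct points of the same color are at distance greater than $L$. Put $Q^+ = B_r(Q)$. By maximality, each point outside $Q^+$ is within $L$ of a point of $Q$ of the same color. If $C$ bounds the cardinalities of the balls of radius $L$, then
\begin{equation} \label{eqn reservoir}
[X_\gamma \setminus Q^+] \le C[Q \cap X_\gamma].
\end{equation}

A $4r$-component of $Q$ has at most $q$ points, since otherwise it would contain two points of the same color within distance $L$. Choose a root in each of these components. Define an admissible map $\sigma : X \to X$ by sending each point within $2r$ of a component to the root of that component, and fixing all other points. This is well defined, and $d(x,\sigma(x)) \le 2r + L$.

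Apply Proposition \ref{prop small walls} to the coloring $(c,1_{Q^+})$, the radius $r' = 3r + L$ and the integer $9CK$, to obtain a tiling $F'$. Let $F$ be the inverse image of $F'$ under $\sigma$. Since $\sigma(B_r(x)) \subseteq B_{r'}(x)$, we have $W_r(F) \subseteq W_{r'}(F')$. If $x \in Q^+$ then $\sigma$ is constant on $B_r(x)$, so $W_r(F) \cap Q^+ = \varnothing$. With \eqref{eqn reservoir} this gives
\[
9CK[W_r(F) \cap X_\gamma] \le [X_\gamma \setminus Q^+] \le C[Q \cap X_\gamma].
\]
By Proposition \ref{prop cancellation}, $K[W_r(F) \cap X_\gamma] \le [Q \cap X_\gamma]$. The union of the resulting injections, over all colors, is the required map $\pi$.
\end{proof}

\section{Absorbing the walls}
\label{section absorbing}

This section is devoted to the following approximation theorem.

\begin{Theorem} \label{thm absorption}
Let $G$ be amenable, let $\CS$ be a finite set of compact open bisections, and let $\varepsilon > 0$. There are a tiling $F$, locally constant functions $b_0, b_1 : X \to [0,1]$, and unitaries $U_0, U_1 \in C_c(G)$, such that for every $S \in \CS$ the functions $b_i^{1/2} T_S b_i^{1/2}$ are supported in $F$ and
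\[
\Bigl\| T_S - \sum_{i=0}^1 U_i\, b_i^{1/2} T_S b_i^{1/2}\, U_i^* \Bigr\| < \varepsilon.
\]
\end{Theorem}

We may assume that $\CS$ is closed under inversion, and we use the graph $\bigcup \CS \setminus X$. For a function $h \in C(X)$ and $S \in \CS$ we have
\begin{equation} \label{eqn commutator}
\|[T_S,h]\| \le \sup\{ |h(x) - h(y)| : d(x,y) \le 1 \}.
\end{equation}

Fix an integer $M > 2/\varepsilon$. Let $e_0, \ldots, e_M$ be the standard basis of $\IC^{M+1}$. Fix a continuous path of unitary matrices $u(t)$, for $0 \le t \le 1$, such that $u(0) = 1$ and such that for $t \ge \frac12$,
\[
u(t)e_0 = e_M, \qquad u(t)e_{k} = e_{k-1} \quad (1 \le k \le M).
\]
Everything else depends on a positive integer $N$, which will tend to infinity while $M$ and $u$ stay fixed.

\subsection*{Copies of the wall}

Choose $F_1,\ldots,F_J$ by Lemma \ref{lem many tilings} for the radius $1$ and the tolerance $1/N$. Let $\rho \ge 1$ bound the diameters of their tiles, and let $z_j(x)$ be the root of the $F_j$-tile of $x$. Choose $\kappa$ injective on balls of radius $2\rho$. Decorate each point $y$ by $\kappa(y)$ and the values $\kappa(sy)$ for $S \in \CS$, writing $0$ where $sy$ is undefined. Let $c(z)$ be the $2\rho$-pattern of $z$.

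If $c(z) = c(z')$, then $\theta = \theta_{z',z}$ has the following two properties.
\begin{enumerate}[(a)]
\item For $x \in B_\rho(z)$ and $S \in \CS$, the point $sx$ is defined if and only if $s\theta(x)$ is, and then $s\theta(x) = \theta(sx)$.
\item If $x,y \in B_\rho(z)$ and $d(x,y) \le \rho$, then $d(\theta(x),\theta(y)) = d(x,y)$.
\end{enumerate}
The first holds because the decorations are preserved. The second holds because paths of length at most $\rho$ from $x$ or $\theta(x)$ stay in the balls of radius $2\rho$.

Apply Theorem \ref{thm partners} to $c$, with $r = N + 2\rho + 1$ and $K = 2MJ$. We obtain a tiling $F$ and maps $\pi_{ikj} : W_r(F) \to X$, for $i \in \{0,1\}$, $1 \le k \le M$ and $1 \le j \le J$. Put
\[
\partial = W_1(F), \qquad P = B_N(\partial).
\]
Then $B_\rho(P) \subseteq W_r(F)$. So we may define admissible maps $t_{ikj} : P \to X$ by
\[
t_{ikj}(x) = \theta_{z',z}(x), \qquad \text{where } z = z_j(x) \text{ and } z' = \pi_{ikj}(z).
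\]
The image under $t_{ikj}$ of the part of $P$ in one $F_j$-tile will be called a \textit{patch}. It lies within $\rho$ of the corresponding point $z'$. Hence the patches are at distance greater than $N$ from each other and from $P$. In particular, the maps $t_{ikj}$ are injective, and their ranges are disjoint from each other and from $P$.

Define $v_{ik} \in C_c(G)$ by $v_{i0} = 1_P$ and, for $k \ge 1$,
\[
v_{ik}\delta_x = J^{-1/2} \sum_{j=1}^J \delta_{t_{ikj}(x)} \quad (x \in P), \qquad v_{ik}\delta_x = 0 \quad (x \notin P).
\]
Then $v_{ik}^* v_{il} = \delta_{kl} 1_P$ for $0 \le k,l \le M$. Finally put
\[
g(x) = \max\{0,\ 1 - d(x,\partial)/N\}.
\]
This function is locally constant and $(1/N)$-Lipschitz. If $g(x) \ne 0$, then $B_1(x) \subseteq P$.

\begin{Lemma} \label{lem almost central}
Let $f \in C[0,1]$ with $f(0) = 0$. Then $\|[T_S, v_{ik}f(g)]\| \to 0$ as $N \to \infty$, for all $S \in \CS$ and all $i$ and $k$.
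\end{Lemma}

\begin{proof}
By \eqref{eqn commutator}, $\|[T_S,f(g)]\| \to 0$. This settles the case $k = 0$. For $k \ge 1$ write $v = v_{ik}$ and $t_j = t_{ikj}$. Since
\[
[T_S, vf(g)] = (T_S v - vT_S) f(g) + v[T_S,f(g)],
\]
it is enough to estimate $T_S v - vT_S$ on the closed span of the $\delta_x$ with $g(x) \ne 0$.

If $sx$ is undefined, both terms annihilate $\delta_x$, by (a). Otherwise $x, sx \in P$, and
\begin{equation} \label{eqn defect}
(T_S v - vT_S)\delta_x = J^{-1/2} \sum_j \bigl( \delta_{s t_j(x)} - \delta_{t_j(sx)} \bigr).
\end{equation}
If $x \notin W_1(F_j)$, then $z_j(sx) = z_j(x)$, and the $j$th term vanishes by (a). At most $J/N$ terms remain. The points $st_j(x)$ are distinct for distinct pairs $(j,x)$, and so are the points $t_j(sx)$. Thus \eqref{eqn defect} is the difference of two operators, each having orthogonal columns of norm at most $N^{-1/2}$. Its norm is therefore at most $2N^{-1/2}$.
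\end{proof}

\subsection*{The two colors}

Put $\chi = \min\{1, 2 - 2g\}$. Thus $\chi = 0$ on $\partial$, and $\chi = 1$ wherever $g \le \frac12$. For $0 \le k \le M$ let
\[
\beta_k = \frac12 - \frac{k}{2M}(1 - \chi).
\]
These functions are $(1/N)$-Lipschitz, and they interpolate from $\beta_0 = \frac12$ to $\beta_M = \frac12 \chi$.

Let $\Omega$ be the union of $P$ and all the patches. Define $a : \Omega \to [0,1]$ by setting, for $x \in P$,
\[
a(x) = \tfrac12, \qquad a(t_{0kj}(x)) = \beta_k(x), \qquad a(t_{1kj}(x)) = 1 - \beta_k(x).
\]
By (b) and the separation of the patches, $a$ is $(1/N)$-Lipschitz on $\Omega$. Extend it to $X$ by
\[
a(x) = \min\Bigl\{1,\ \inf_{y \in \Omega} \bigl( a(y) + d(x,y)/N \bigr) \Bigr\}.
\]
The extension is $(1/N)$-Lipschitz with values in $[0,1]$. It is locally constant, since only the points of $B_N(x)$ matter in this formula. We now define
\[
a_0 = a, \qquad a_1 = 1 - a, \qquad b_i = \chi a_i,
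\]
and
\[
U_i = 1 + \sum_{k,l=0}^M v_{ik} f_{kl}(g) v_{il}^*, \qquad \text{where } f_{kl}(t) = u(t)_{kl} - \delta_{kl}.
\]

\begin{Lemma} \label{lem unitaries}
For $i = 0,1$ the element $U_i$ is unitary, and
\begin{enumerate}[(i)]
\item $\|U_i b_i U_i^* - a_i\| \le 1/(2M)$;
\item $\|[T_S,U_i]\| \to 0$ as $N \to \infty$, for all $S \in \CS$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $V : \IC^{M+1} \otimes \ell^2(P) \to \ell^2(X)$ be the isometry with components $v_{i0}, \ldots, v_{iM}$. Then $U_i = Vu(g)V^* + (1 - VV^*)$, which is unitary.

(i) We have $\chi = 1$ on the patches. So the definition of $a$ gives
\begin{align*}
a_i V &= V \diag(\beta_0, \beta_1, \ldots, \beta_M), \\
b_i V &= V \diag(\beta_M, \beta_1, \ldots, \beta_M).
\end{align*}
In particular $a_i$ and $b_i$ commute with $VV^*$. They agree on the range of $1 - VV^*$, because $a_i - b_i$ is supported in $P$ and $1_P \le VV^*$. It therefore suffices to compare the matrices
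\[
u(g) \diag(\beta_M, \beta_1, \ldots, \beta_M) u(g)^* \quad \text{and} \quad \diag(\beta_0, \beta_1, \ldots, \beta_M)
\]
at each point of $P$. Where $g \le \frac12$, all the $\beta_k$ equal $\frac12$, and the two matrices coincide. Where $g \ge \frac12$, the first matrix is $\diag(\beta_1, \ldots, \beta_M, \beta_M)$. This differs from the second by at most $1/(2M)$.

(ii) Since $f_{kl}(0) = 0$, we can write $f_{kl} = f' \overline{f''}$ with $f', f'' \in C[0,1]$ vanishing at $0$. Then
\[
v_{ik} f_{kl}(g) v_{il}^* = \bigl(v_{ik} f'(g)\bigr) \bigl(v_{il} f''(g)\bigr)^*.
\]
The number of terms and the functions $f', f''$ do not depend on $N$. As $\CS$ is closed under inversion, the claim follows from Lemma \ref{lem almost central}.
\end{proof}

\begin{proof} \textit{(of Theorem \ref{thm absorption}.)}
The function $b_i$ vanishes on $\partial = W_1(F)$. So if $b_i(x) \ne 0$ and $sx$ is defined, then $(sx,x) \in F$. Thus $b_i^{1/2} T_S b_i^{1/2}$ is supported in $F$.

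Since $b_i$ is $(3/N)$-Lipschitz, \eqref{eqn commutator} gives $\|b_i^{1/2} T_S b_i^{1/2} - b_i T_S\| \le (3/N)^{1/2}$. By Lemma \ref{lem unitaries},
\begin{equation} \label{eqn one color}
\bigl\| U_i b_i^{1/2} T_S b_i^{1/2} U_i^* - a_i T_S \bigr\| \le (3/N)^{1/2} + \|[T_S,U_i]\| + \frac{1}{2M}.
\end{equation}
For large $N$ the right side is less than $1/M$. Since $a_0 + a_1 = 1$ and $2/M < \varepsilon$, adding the two estimates finishes the proof.
\end{proof}

\section{The nuclear dimension of $C_r^*(G)$}
\label{section main}

We no longer assume that the unit space is compact.

\begin{Theorem} \label{main theorem}
Let $G$ be a locally compact Hausdorff principal \'etale groupoid with totally disconnected unit space. If $G$ is amenable, then $\dimnuc C_r^*(G) \le 1$. Otherwise $\dimnuc C_r^*(G) = \infty$.
\end{Theorem}

\begin{proof}
Finite nuclear dimension implies nuclearity, and hence amenability of $G$. This proves the second statement. Now let $G$ be amenable, and put $A = C_r^*(G)$.

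Suppose first that $X$ is compact. Given $\CS$ and $\varepsilon$, take $F$, $b_i$ and $U_i$ from Theorem \ref{thm absorption}. By Lemma \ref{lem finite dimensional}, the elements $b_i^{1/2} T_S b_i^{1/2}$ lie in a finite dimensional $C^*$-subalgebra $D \subseteq A$. By Arveson's extension theorem there is a completely positive contraction $E : A \to D$ that is the identity on $D$. Define $\psi : A \to D \oplus D$ and $\phi : D \oplus D \to A$ by
\begin{align*}
\psi(T) &= \bigl( E(b_0^{1/2} T b_0^{1/2}),\ E(b_1^{1/2} T b_1^{1/2}) \bigr), \\
\phi(d_0,d_1) &= U_0 d_0 U_0^* + U_1 d_1 U_1^*.
\end{align*}
Then $\psi$ is completely positive and contractive, and $\phi$ restricts to a $*$-homomorphism on each summand. Moreover $\|\phi\psi(T_S) - T_S\| < \varepsilon$ for $S \in \CS$. Since $\|\phi\psi\| \le 2$ and the $T_S$ span a dense subspace, $\dimnuc A \le 1$.

In general, $A$ is the closure of the directed union of the corners $1_U A 1_U = C_r^*(G|_U)$, for compact open $U \subseteq X$. These corners are nuclear, so the first case applies to them. Composing their approximations with the compressions by $1_U$ gives the result for $A$.
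\end{proof}

\begin{Corollary} \label{cor Roe}
Let $Y$ be a metric space of bounded geometry. Then
\[
\dimnuc C_u^*(Y) =
\begin{cases}
0, &\text{ if } \asdim Y = 0, \\
1, &\text{ if } \asdim Y > 0 \text{ and $Y$ has property A}, \\
\infty, &\text{ if $Y$ does not have property A}.
\end{cases}
\]
In particular, $\dimnuc C_u^*(\IZ^d) = 1 < d = \asdim \IZ^d$ for every $d \ge 2$.
\end{Corollary}

\begin{proof}
By Example \ref{ex coarse} and Theorem \ref{main theorem}, the dimension is at most one if $Y$ has property A, and is infinite otherwise. If $\asdim Y = 0$, the dimension is zero by \cite[Theorem 8.5]{winzac}. Conversely, an algebra of nuclear dimension zero is locally finite dimensional (\cite[Remark 2.2(iii) and Proposition 2.6]{winzac}). For $C_u^*(Y)$ this forces $\asdim Y = 0$, by \cite[Theorem 2.2]{liwil}.
\end{proof}

\begin{Corollary} \label{cor actions}
Let a discrete group $H$ act freely and amenably on a totally disconnected locally compact Hausdorff space $X$. Then $C_0(X) \rtimes_r H$ has nuclear dimension at most one. In particular, this holds for every free action of an amenable group on such a space.
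\end{Corollary}

\begin{proof}
The transformation groupoid satisfies the hypotheses of Theorem \ref{main theorem}.
\end{proof}

\begin{Remark}
Neither standing hypothesis on $G$ can be omitted. The group $\IZ^d$ is an amenable ample groupoid, and the space $[0,1]^d$ is an amenable principal \'etale groupoid. Both have $C^*$-algebras of nuclear dimension $d$. Our theorem therefore says nothing about groupoids with isotropy, such as those of \cite{mitspi}.
\end{Remark}

\begin{Remark}
In our approximations the finite dimensional algebra $D$ is compatible with the diagonal $C(X)$, but the algebras $U_i D U_i^*$ need not be. The reason is that $v_{ik}$ spreads each point of the wall over $J$ different patches. By the theorem of Li, Liao and Winter quoted in the introduction, some such departure from the diagonal is unavoidable for $C_u^*(Y)$ when $\asdim Y \ge 2$.
\end{Remark}

\section{Twists and diagonals}
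\label{section twists}

The combinatorial part of the proof concerns only $G$, and the analytic part is stable under small changes of phase. This leads to a statement that does not mention groupoids. Diagonals are understood in the sense of Kumjian (\cite{kumjian}).

\begin{Theorem} \label{thm diagonal}
Let $A$ be a separable nuclear $C^*$-algebra containing a $C^*$-diagonal with totally disconnected spectrum. Then $\dimnuc A \le 1$.
\end{Theorem}

\begin{proof}
By \cite{kumjian} (see also \cite{renault}), $A = C_r^*(G,\mathcal{L})$ for a Fell line bundle $\mathcal{L}$ over a Hausdorff principal \'etale groupoid $G$ whose unit space $X$ is the spectrum of the diagonal. Passing to corners as in Theorem \ref{main theorem}, we may assume that $X$ is compact. By \cite{takeishi}, nuclearity of $A$ implies that $G$ is amenable.

Over any compact open subset of $G$, the bundle $\mathcal{L}$ has a continuous section of norm one. Such sections over bisections span a dense subspace of $A$. Let the $T_S$ now be a finite family of these, closed under adjoints. Choose a unit vector in each fiber of $\mathcal{L}$ used in the regular representations. Then $A$ acts on $\ell^2(X)$, and each $T_S$ is a partial permutation multiplied by phases. We repeat section \ref{section absorbing} with two changes.

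First we refine the coloring $c$. Let $\nu$ be a continuous section of norm one over $\{(y,z) : d(y,z) \le 2\rho\}$. For $y \in B_\rho(z)$ with $sy$ defined, put
\[
h_S(y,z) = \nu(sy,z)^*\, T_S(sy,y)\, \nu(y,z) \in \mathcal{L}_{(z,z)} = \IC.
\]
This is a continuous function on a compact open subset of $G$, so it is within $1/N$ of a locally constant function. Let $c(z)$ also record the values of that function at the pairs $(y,z)$, indexed by $\kappa(y)$.

Second, we lift each map $t = t_{ikj}$ to a section $\hat t$ of norm one. Let $\omega$ be a continuous section of norm one over the graph of $\pi_{ikj}$. For $x \in P$, with $z = z_j(x)$, $z' = \pi_{ikj}(z)$ and $x' = t(x)$, put
\[
\hat t(x',x) = \nu(x',z')\, \omega(z',z)\, \nu(x,z)^*.
\]
We set $v_{ik} = J^{-1/2} \sum_j \hat t_{ikj}$ for $k \ge 1$.

Suppose that $g(x) \ne 0$, that $sx$ is defined, and that $x \notin W_1(F_j)$. Put $\xi = \nu(sx',z')\, \omega(z',z)\, \nu(x,z)^*$, a vector of norm one. Then
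\[
T_S(sx',x')\, \hat t(x',x) = h_S(x',z')\, \xi, \qquad \hat t(sx',sx)\, T_S(sx,x) = h_S(x,z)\, \xi.
\]
Since $c(z) = c(z')$, these differ by at most $2/N$. So the terms of \eqref{eqn defect} that vanished before now contribute an operator with orthogonal columns of norm at most $2/N$. The other terms are estimated as before, and Lemma \ref{lem almost central} remains true. Lemma \ref{lem unitaries} and the estimate \eqref{eqn one color} are unaffected by the phases.

Finally, a section of norm one over the graph of the root map of $F$ trivializes $\mathcal{L}|_F$ as a Fell bundle. By Lemma \ref{lem finite dimensional}, the elements $b_i^{1/2} T_S b_i^{1/2}$ are therefore arbitrarily close to a finite dimensional subalgebra $D$ of $A$. The maps $\psi$ and $\phi$ from the proof of Theorem \ref{main theorem} then give the required approximations.
\end{proof}

\end{document}
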